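\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ddb}{i\partial\bar\partial}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Scalar-Flat K\"ahler Metrics That Are Not Asymptotically Conical}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A complete Calabi--Yau metric with Euclidean volume growth and quadratic curvature decay is asymptotically conical (AC). We show that this fails for scalar-flat K\"ahler metrics on quasi-projective manifolds, in every complex dimension $n\geq 3$. Our metrics oscillate periodically in $\log r$. Their tangent cones at infinity form a circle of pairwise non-isometric spaces, none of which is a metric cone. Up to a diffeomorphism, they are arbitrarily close to a scalar-flat AC metric in the same K\"ahler class. We also prove a monotonicity formula for Reeb-invariant scalar-flat K\"ahler metrics. It yields an inequality whose equality case rules out such oscillation.
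\end{abstract}

\maketitle

\section{Introduction and Statement of Main Theorems}

The Burns metric on the blow-up of $\CC^2$ is the simplest complete K\"ahler metric that is scalar-flat but not Ricci-flat. Away from the exceptional curve it is
\[
\omega=\ddb\big(|z|^2+c\log|z|^2\big).
\]
Thus it is a cone metric plus a decaying term, and $c$ is a multiple of the mass. Hein and LeBrun \cite{HL} computed the mass of all asymptotically locally Euclidean (ALE) K\"ahler manifolds. Yao \cite{Y1} extended their formula to manifolds asymptotic to Ricci-flat K\"ahler cones. Under suitable decay conditions he showed that scalar-flat metrics on such manifolds have an expansion of the same shape, and later that they are unique in their K\"ahler class \cite{Y2}. All of this assumes that the metric converges to a cone. We ask whether that assumption is automatic.

A \emph{K\"ahler cone} is a manifold $C=(0,\infty)\times L$, with $L$ closed, carrying a K\"ahler metric of the form $dr^2+r^2g_L$. Its \emph{Reeb field} is $J(r\partial_r)$, and it is \emph{regular} if this field generates a free circle action. A complete manifold is \emph{asymptotically conical} (AC) if, outside a compact set, its metric converges to a cone metric at a polynomial rate, with derivatives. An AC manifold of complex dimension $n$ has Euclidean volume growth and quadratic curvature decay:
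\begin{equation}\label{eq:hyp}
\operatorname{Vol}B(p,r)\geq c\,r^{2n},\qquad |\mathrm{Rm}|=O(r^{-2}).
\end{equation}
A \emph{tangent cone at infinity} is a pointed Gromov--Hausdorff limit of rescalings $\lambda_j^2g$ with $\lambda_j\to0$.

For Ricci-flat metrics, \eqref{eq:hyp} is enough. The tangent cones are metric cones by Cheeger--Colding \cite{CC}. They are unique by Cheeger--Tian \cite{CT} in the integrable case and by Colding--Minicozzi \cite{CM} in general. In the Calabi--Yau case, Sun and Zhang \cite{SZ}, building on \cite{DS}, proved that the metric is AC.

For scalar-flat K\"ahler metrics there is no Bishop--Gromov inequality, but several positive results are known. Under finite curvature energy and a Sobolev inequality one obtains ALE ends \cite{TV,CW}. Klemmensen \cite{Kl} proved that a constant scalar curvature K\"ahler metric uniformly equivalent to a Calabi--Yau cone metric is itself a cone metric; see also Benabida \cite{Ben}. This leaves a basic question.

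\smallskip
\noindent\emph{Is a complete scalar-flat K\"ahler manifold of finite topological type satisfying \eqref{eq:hyp} asymptotically conical? Are its tangent cones at least metric cones?}
\smallskip

Our main result, Theorem \ref{thm:main}, answers both questions negatively in every dimension $n\geq3$. For $a>0$ let
\[
E_a=\CC\big/\big(a\ZZ+\tfrac{2\pi i}{a}\ZZ\big).
\]
Let $X_a$ be the total space of the line bundle over $E_a\times\PP^{n-2}$ which has degree $-1$ on both factors. It is a quasi-projective resolution of a cone singularity. Let $C_a\subset X_a$ be the complement of the zero section. We first construct the model at infinity. For a metric space $Y$, we write $\lambda Y$ for its rescaling by $\lambda$.

\begin{mtheorem}[periodic ends]\label{thm:per}
For every $n\geq3$ there are $a>0$ and a scalar-flat K\"ahler metric on $C_a$, uniformly equivalent to a K\"ahler cone metric, whose metric completion $Y$ has the following property. The set of $\lambda>0$ for which $\lambda Y$ is isometric to $Y$ is an infinite cyclic group. In particular, $Y$ is not a metric cone.
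\end{mtheorem}

These ends can be filled in smoothly.

\begin{mtheorem}[main theorem]\label{thm:main}
Let $n\geq3$, $k\geq2$ and $\delta>0$. There are $a>0$ and two complete scalar-flat K\"ahler metrics $g_0$ and $g$ on $X_a$, in the same K\"ahler class, with the following properties.
\begin{enumerate}
\item[(i)] The metric $g_0$ is AC.
\item[(ii)] There is a diffeomorphism $\Theta$ of $X_a$ such that
\[
|\nabla^j(\Theta^*g-g_0)|_{g_0}\leq\delta\,r^{-j},\qquad 0\leq j\leq k,
\]
where $r\geq 1$ is a radius function for $g_0$. Moreover, $g$ satisfies \eqref{eq:hyp}.
\item[(iii)] The tangent cones of $g$ at infinity are exactly the spaces $\lambda Y$, $\lambda>0$, with $Y$ as in Theorem \ref{thm:per}. They form a circle of pairwise non-isometric spaces, and none of them is a metric cone.
\end{enumerate}
\end{mtheorem}

So the Ricci-flat structure theory does not extend to scalar-flat K\"ahler metrics, even near an AC solution.

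The closest earlier examples known to us are LeBrun's anti-self-dual Hermitian metrics on blown-up Hopf surfaces \cite{LeB}. Their cyclic covers are discretely self-similar scalar-flat K\"ahler surfaces, but they contain infinitely many exceptional curves. Hattori's hyperk\"ahler manifolds with many tangent cones \cite{Hat} do not have Euclidean volume growth. The K\"ahler metrics of Dai and Zhang \cite{DZ} have non-unique tangent cones and $\Ric\geq0$, so all of their tangent cones are metric cones.

Our mechanism is different. On a Ricci-flat cone, the linearized scalar curvature is $-\Delta^2$ and its indicial roots are real. On a scalar-flat cone the Ricci term can make them complex. As $a$ varies, a conjugate pair crosses the line of scale-invariant perturbations, and a Hopf bifurcation occurs with $\log r$ as time. We treat it in the manner of Crandall and Rabinowitz \cite{CR}. The idea of viewing an elliptic equation on a cylinder as a dynamical system goes back to Kirchg\"assner \cite{Kir}.

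Finally, we give a condition that excludes oscillation. Like the positive mass theorem, it is the equality case of an inequality. A \emph{blow-down} of a metric $\omega$ on the end of a K\"ahler cone is a smooth limit of $\lambda^{-2}D_\lambda^*\omega$ along a sequence $\lambda\to\infty$, where $D_\lambda$ is the dilation $r\mapsto\lambda r$.

\begin{mtheorem}\label{thm:ineq}
Let $(C,\omega_C)$ be a K\"ahler cone of dimension $n\geq2$, with link $L$ and scalar curvature $S(\omega_C)$. Let $\omega=\ddb\Phi$ be a scalar-flat K\"ahler metric on $\{r>R\}$ which is Reeb-invariant and uniformly equivalent to $\omega_C$. Then
\begin{equation}\label{eq:ineq}
\int_L S(\omega_C)\,d\mathrm{Vol}_L\geq0.
\end{equation}
If equality holds, then every blow-down of $\omega$ is a scalar-flat K\"ahler cone metric. If in addition $C$ is regular, these cones are all isometric.
\end{mtheorem}

The metrics of Theorem \ref{thm:main} satisfy these hypotheses, with \eqref{eq:ineq} strict but arbitrarily close to equality (Remark \ref{rem:sharp}). So the threshold in Theorem \ref{thm:ineq} is sharp.

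\section{Preliminary on Analysis}

We write $m=n-1$, $S=\operatorname{tr}_\omega\Ric$ and $\Delta=\operatorname{tr}_\omega\ddb$. The derivative of $S$ in the direction $\ddb f$ is $-\LL f$, where
\begin{equation}\label{eq:lich}
\LL f=\Delta^2f+\langle\Ric,\ddb f\rangle .
\end{equation}
If $S=0$, then $\LL=\mathcal D^*\mathcal D$ with $\mathcal Df=\bar\partial\nabla^{1,0}f$.

\subsection{The background metrics}\label{ss:back}
We use the Calabi ansatz in the form given in \cite{HS}. Identify all the curves $E_a$ with one real torus $E$, by linear maps matching the two generators of the lattices. The form $\omega_E=dx\wedge dy$ has area $2\pi$ and does not depend on $a$. Put
\[
B=E\times\PP^{n-2},\qquad\omega_B=\omega_E+\omega_{FS},\qquad\Ric_B=m\,\omega_{FS}.
\]
The scalar curvature of $B$ is $nm\beta_0$, where
\[
\beta_0=\frac{n-2}{n}.
\]

Fix a Hermitian line bundle over $B$ with a product connection whose connection form $\eta$ satisfies $d\eta=\omega_B$. For each $a$, this connection makes the bundle holomorphic, with total space $X_a$. Let $X$ be the underlying smooth manifold and $L$ the unit circle bundle. Let $\tau=1+|w|^2$ on $X$, where $w$ is the fibre coordinate. On $C=(0,\infty)\times L$, let $\tau$ be the first coordinate.

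A positive function $\varphi(\tau)$ defines a K\"ahler structure
\[
\omega=\tau\omega_B+d\tau\wedge\eta,\qquad g=\tau g_B+\frac{d\tau^2}{2\varphi}+2\varphi\,\eta^2 .
\]
The form $\omega$ is independent of $a$ and $\varphi$, while the complex structure depends on both. Define $t$ by $dt=d\tau/\varphi$. The fibrewise radial map that turns $e^t$ into the squared norm is holomorphic into $X_a$. We have $\ddb t=\omega_B$ and $\omega=\ddb\int\tau\,dt$. For a circle-invariant function $f$,
\begin{equation}\label{eq:ddb}
\ddb f=f_t\,\omega_B+f_{tt}\,i\partial t\wedge\bar\partial t+i\partial t\wedge\bar\partial_Bf_t+i\partial_Bf_t\wedge\bar\partial t+i\partial_B\bar\partial_Bf .
\end{equation}
Since $\Ric=\Ric_B-\ddb\log(\tau^m\varphi)$, it follows that
\begin{equation}\label{eq:calabi}
\Delta f=\frac{(\tau^m\varphi f_\tau)_\tau}{\tau^{m}}+\frac{\Delta_Bf}{\tau},\qquad
S=\frac{nm\beta_0}{\tau}-\frac{(\tau^m\varphi)''}{\tau^{m}} .
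\end{equation}

For $\beta>0$ we use two profiles.

\emph{On $C$}, take $\varphi=\beta\tau$. This gives a K\"ahler cone $g^C_{a,\beta}$, biholomorphic to $C_a$, with $r^2=2\tau/\beta$ and
\begin{equation}\label{eq:riccone}
\Ric=-n\beta\,\omega_E+(m-n\beta)\,\omega_{FS}.
\end{equation}

\emph{On $X$}, take
\[
\varphi=\beta\tau+(1-n\beta)\tau^{1-m}+(m\beta-1)\tau^{-m}.
\]
Then $\varphi(1)=0$ and $\varphi'(1)=1$. Also $\varphi>0$ for $\tau>1$, because $\tau^m\varphi$ is convex. So we get a smooth complete K\"ahler metric $g_{a,\beta}$ on $X$, and its complex structure is biholomorphic to that of $X_a$. It is AC, and differs from $g^C_{a,\beta}$ by a relative error $O(\tau^{-m})$.

By \eqref{eq:calabi}, both metrics have scalar curvature
\begin{equation}\label{eq:scal}
S=nm(\beta_0-\beta)/\tau .
\end{equation}
In particular, both are scalar-flat when $\beta=\beta_0$.

Fix $\alpha\in(0,1)$. H\"older norms on $X$ are taken with respect to the asymptotically cylindrical metric $\tau^{-1}g_{a,\beta_0}$, for one fixed $a$. Let $\C^{k,\alpha}_s$ be the space of circle-invariant functions $f$ with $\|\tau^{-s}f\|_{C^{k,\alpha}}<\infty$. A potential of weight $s=1$ changes the metric by a bounded amount.

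Using the complex structure with parameters $(a,\beta)$, define on $X$ and on $C$ respectively
\[
\F^X_{a,\beta}(\psi),\ \ \F^C_{a,\beta}(\psi)\ =\ \tau\,S\big(\omega+\ddb(\tau\psi)\big).
\]
These are smooth functions of $(a,\beta)$ and of the $4$-jet of $\psi$. For small jets, all their derivatives are bounded uniformly in $\tau$. The operator $\F^C_{a,\beta}$ commutes with dilations of $\tau$, which are holomorphic homotheties.

On $\{\tau\geq2\}$, the coefficients of the two operators differ by $O(\tau^{-m})$. The operators agree at $\psi=0$ by \eqref{eq:scal}. Hence, for small $\psi$,
\begin{equation}\label{eq:diff}
\big\|\tau^{m}\big(\F^X_{a,\beta}(\psi)-\F^C_{a,\beta}(\psi)\big)\big\|_{C^{k,\alpha}(\tau\geq2)}\leq c\,\|\psi\|_{C^{k+4,\alpha}(\tau\geq 2)} .
\end{equation}

\subsection{The Lichnerowicz operator on the cone}

\begin{lem}\label{lem:ind}
Let $\kappa$ be a function on $E_a$ with $\Delta_E\kappa=-\beta_0\mu\,\kappa$. On the scalar-flat cone $g^C_{a,\beta_0}$, for every $s\in\CC$,
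\[
\LL(\tau^s\kappa)=\beta_0^2\,P_\mu(s)\,\tau^{s-2}\kappa,
\]
where
\[
P_\mu(s)=(\zeta-\mu)^2+m\zeta,\qquad\zeta=(s-1)(s+m).
\]
\end{lem}

\begin{proof}
By \eqref{eq:calabi},
\[
\Delta(\tau^s\kappa)=\beta_0\big(s(s+m)-\mu\big)\tau^{s-1}\kappa.
\]
By \eqref{eq:riccone}, $\Ric=-(n-2)\omega_E+\omega_{FS}$. So \eqref{eq:ddb} gives, for $f=\tau^s\kappa$,
\[
\langle\Ric,\ddb f\rangle=\tau^{-2}\big(-(n-2)(f_t+\Delta_Ef)+(n-2)f_t\big)=n\beta_0^2\mu\,\tau^{s-2}\kappa .
\]
Therefore
\[
P_\mu(s)=\big(s(s+m)-\mu\big)\big((s-1)(s+m-1)-\mu\big)+n\mu .
\]
The quantities $s(s+m)$ and $(s-1)(s+m-1)$ have product $\zeta(\zeta+m)$ and sum $2\zeta+n$. Substituting gives the formula.
\end{proof}

The scale-invariant perturbations are those with $\re s=1$. Put
\[
b_*=\frac{m}{2\sqrt{n^2+m}},\qquad\mu_*=\frac m2-b_*^2>0 .
\]

\begin{lem}\label{lem:roots}
Let $\mu,b\in\RR$. Then $P_\mu(1+ib)=0$ if and only if $(\mu,b)=(0,0)$ or $(\mu,b)=(\mu_*,\pm b_*)$. The map $(\mu,b)\mapsto P_\mu(1+ib)\in\CC$ is a local diffeomorphism at $(\mu_*,b_*)$.
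\end{lem}

\begin{proof}
For $s=1+ib$ we have $\zeta=-b^2+inb$. With $p=\mu+b^2$,
\[
\re P_\mu=p^2-(n^2+m)b^2,\qquad\im P_\mu=nb\,(m-2p).
\]
If $b=0$, a root requires $\mu=0$. If $b\neq0$, it requires $p=m/2$, and then $b^2=b_*^2$. At $(\mu_*,b_*)$, the Jacobian with respect to the coordinates $(p,b)$ is $-4n(n^2+m)b_*^2\neq0$.
\end{proof}

On $E_a$ we have $\Delta_E=\frac12(\partial_x^2+\partial_y^2)$. The eigenfunctions that are even under $(x,y)\mapsto(-x,-y)$ are spanned by
\[
\cos(2\pi jx/a+lay),\qquad j,l\in\ZZ,
\]
with $\beta_0\mu=2\pi^2j^2/a^2+l^2a^2/2$. These functions on $E$ do not depend on $a$. Define $a_*$ and $\kappa_1$ by
\[
2\pi^2/a_*^2=\beta_0\mu_*,\qquad\kappa_1=\cos(2\pi x/a).
\]

At $a=a_*$, the function $\kappa_1$ spans the even eigenfunctions with $\mu=\mu_*$. Indeed, any other would have $j=0$ and $a_*^2=2\pi/|l|$. This gives $\beta_0\mu_*=\pi|l|$, which is impossible because $\beta_0\mu_*$ is rational.

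For example, if $n=3$ then $\mu_*=10/11$, $b_*^2=1/11$ and $a_*^2=33\pi^2/5$.

\subsection{The Lichnerowicz operator on $X$}
The next proposition adapts a standard vanishing argument; compare \cite{AP}.

\begin{pro}\label{pro:surj}
Let $\LL$ be the operator \eqref{eq:lich} of $g_{a_*,\beta_0}$. There is $s\in(0,1)$ such that, for every $k\geq0$, the map $\LL:\C^{k+4,\alpha}_s\to\C^{k,\alpha}_{s-2}$ has a bounded right inverse.
\end{pro}

\begin{proof}
The operator $\tau^2\LL$ is elliptic and asymptotically translation invariant in $\log\tau$. The operator $\LL$ is formally self-adjoint, and the volume form is comparable to $\tau^m d\tau$. We use the Lockhart--McOwen theorem \cite{LM}, in the H\"older form of \cite[Section 6]{Mar}. It says that for $s$ outside a discrete set, $\LL$ is Fredholm, and its image is the annihilator of its kernel in the dual weight $1-m-s$. Averaging over the circle gives the same statement for invariant functions. Fix such an $s\in(0,1)$.

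Let $h\in\C^{4,\alpha}_{1-m-s}$ satisfy $\LL h=0$. Integrate $h\LL h$ by parts against a cut-off function at $\tau\approx R$. The error is $O(R^{1-m-2s})$, which tends to zero. Hence $\mathcal Dh=0$, and $\nabla^{1,0}h$ is a holomorphic vector field.

This field is invariant under the circle, and therefore under the $\CC^*$-action on the fibres. On the end, the metric is uniformly equivalent to a cone metric on which $\RR_{>0}\subset\CC^*$ acts by homotheties. So along each ray, the length of the field is either zero or tends to infinity. Since it decays, the field vanishes on the end, and hence everywhere. Thus $h=0$.

So $\LL$ is surjective. Its kernel is finite-dimensional, so it has a bounded right inverse.
\end{proof}

\section{Periodic Ends: Proof of Theorem \ref{thm:per}}

\subsection{The bifurcation}
Let $\theta$ be the coordinate on $S^1=\RR/2\pi\ZZ$. Consider functions $\psi(\theta,z)$ on $S^1\times E$ that are even in $z$. For $b>0$, regard $\psi$ as a function on $C$ by substituting $\theta=b\log\tau$.

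The operator $\F^C_{a,\beta}$ preserves this class of functions. Indeed, it commutes with dilations, and by \eqref{eq:ddb} it commutes with the holomorphic isometries of $B$. For each $k\geq0$ we obtain a smooth map
\[
(\psi,a,\beta,b)\longmapsto\F(\psi;a,\beta,b)\in C^{k,\alpha}_{\rm even}(S^1\times E),
\]
defined for small $\psi\in C^{k+4,\alpha}_{\rm even}(S^1\times E)$.

\begin{pro}\label{pro:hopf}
For small $\epsilon$, the equation $\F=0$ has a solution depending smoothly on $\epsilon$, with
\[
\psi_\epsilon=\epsilon\,\kappa_1\cos\theta+O(\epsilon^2)\quad\text{in }C^{k+4,\alpha},
\]
and
\[
a=a_*+O(\epsilon),\qquad b=b_*+O(\epsilon),\qquad\beta=\beta_0+O(\epsilon^2).
\]
\end{pro}

\begin{proof}
By \eqref{eq:scal}, $\F(0;a,\beta,b)=nm(\beta_0-\beta)$. Write the derivative in $\psi$ at $(0;a,\beta_0,b)$ as $-\LL_{a,b}$. This is an elliptic operator with constant coefficients on the torus $S^1\times E$. By Lemma \ref{lem:ind},
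\begin{equation}\label{eq:mult}
\LL_{a,b}(e^{ij\theta}\kappa)=\beta_0^2\,P_\mu(1+ijb)\,e^{ij\theta}\kappa,\qquad j\in\ZZ .
\end{equation}
By Lemma \ref{lem:roots} and the choice of $a_*$, the kernel of $\LL_{a_*,b_*}$ on even functions is
\[
K=\operatorname{span}\{1,\ \kappa_1\cos\theta,\ \kappa_1\sin\theta\}.
\]
The operator restricts to an isomorphism between the $L^2$-orthogonal complements of $K$ in the two H\"older spaces.

For $\psi'\perp K$ and $\beta'\in\RR$, put
\[
\mathcal G(\epsilon;\psi',\beta',a,b)=\epsilon^{-1}\F\big(\epsilon(\kappa_1\cos\theta+\psi');\,a,\ \beta_0+\epsilon\beta',\ b\big).
\]
Since $\F(0;a,\beta_0,b)=0$, this extends smoothly to $\epsilon=0$, where
\[
\mathcal G=-nm\beta'-\LL_{a,b}\psi'-\beta_0^2\re\big(P_{\mu(a)}(1+ib)e^{i\theta}\big)\kappa_1,\qquad\mu(a)=\frac{2\pi^2}{\beta_0a^2}.
\]
This vanishes at $(\psi',\beta',a,b)=(0,0,a_*,b_*)$. At that point:
\begin{itemize}
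\item the derivative in $\psi'$ is an isomorphism onto $K^\perp$;
\item the derivative in $\beta'$ is an isomorphism onto the constants;
\item the derivative in $(a,b)$ is an isomorphism onto $\operatorname{span}\{\kappa_1\cos\theta,\kappa_1\sin\theta\}$, by Lemma \ref{lem:roots} and $\mu'(a_*)\neq0$.
\end{itemize}
The implicit function theorem gives a solution with $(\psi',\beta',a-a_*,b-b_*)=O(\epsilon)$.
\end{proof}

From now on, $a,\beta,b$ denote these functions of $\epsilon$. The form
\[
\omega^C_\epsilon=\omega+\ddb\big(\tau\,\psi_\epsilon(b\log\tau,z)\big)
\]
is scalar-flat and K\"ahler, and it is smooth by elliptic regularity. It is uniformly equivalent to the cone metric $g^C_{a,\beta}$, so its completion $Y$ is obtained by adding one point $o$.

With $T=2\pi/b$, the dilation $\tau\mapsto e^T\tau$ multiplies $\omega^C_\epsilon$ by $e^T$. Thus $e^{T/2}Y$ is isometric to $Y$.

\subsection{The space $Y$ is not a cone}
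Let $\epsilon\neq0$ be small. We detect the oscillation with two eigenvalues of the Ricci endomorphism of $T^{1,0}C$.

For the cone $g^C_{a,\beta}$, formula \eqref{eq:riccone} gives the eigenvalues of $\tau\Ric$. They are $-(n-2)+O(\epsilon^2)$ along $E$, then $0$ along the radial complex line, and $1+O(\epsilon^2)$ along $\PP^{n-2}$. The first two are simple. So the smallest and second smallest Ricci eigenvalues of $\omega^C_\epsilon$, which we call $\rho_1$ and $\rho_0$, are simple too. In particular
\begin{equation}\label{eq:rho1}
\tau\rho_1=-(n-2)+O(\epsilon).
\end{equation}
All error terms here are uniform on $C$, by periodicity.

We have $\Ric(\omega^C_\epsilon)=\Ric(\omega)-\ddb F$, where $F=\log\big((\omega^C_\epsilon)^n/\omega^n\big)$. By \eqref{eq:calabi},
\[
F=\epsilon\,\re(A\tau^{ib})\,\kappa_1+O(\epsilon^2)\quad\text{in }C^2,\qquad A=\beta(1+ib)(n+ib)-\frac{2\pi^2}{a^2}.
\]
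Since $\im A=\beta b(n+1)$, the number $A$ stays away from zero.

The form $\Ric(\omega)$ annihilates the radial line. So, to first order, $\rho_0$ equals the radial diagonal entry $-F_{tt}/(\beta\tau)$ of $-\ddb F$. Using $\partial_t=\beta\tau\partial_\tau$, we get
\begin{equation}\label{eq:rho0}
\tau\rho_0=\epsilon\,\beta b^2\re(A\tau^{ib})\,\kappa_1+O(\epsilon^2).
\end{equation}

Define two functions on $C$, both determined by the Riemannian metric:
\[
h=\log\frac{n-2}{|\rho_1|}=\log\tau+O(\epsilon),\qquad I=\frac{\rho_0}{\rho_1}.
\]
Let $\Omega\subset\RR^2$ be the image of $(h,I)$. It is closed, because it is the union of the translates of a compact set by $T\ZZ\times\{0\}$. Rescaling the metric by $\lambda^2$ translates $\Omega$ by $(2\log\lambda,0)$.

Choose $h_0$ with $\re(Ae^{ibh_0})=0$. By \eqref{eq:rho1} and \eqref{eq:rho0}, we have $I=O(\epsilon^2)$ on $\{h=h_0\}$. On the other hand, $|I|\geq c|\epsilon|$ at points where $\kappa_1=1$ and $A\tau^{ib}$ is real, with $c>0$ independent of $\epsilon$. So for small $\epsilon\neq 0$, the set $\Omega$ is not invariant under all horizontal translations. The horizontal translations preserving $\Omega$ thus form a proper closed subgroup of $\RR$, which must be discrete.

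The curvature of $Y$ is unbounded near $o$ and nowhere else. Hence an isometry $Y\to\lambda Y$ fixes $o$, and restricts to a Riemannian isometry on $C$. It follows that $\{\lambda:\lambda Y\cong Y\}$ is a discrete subgroup of $\RR_{>0}$. It contains $e^{T/2}$, so it is infinite cyclic.

A metric cone is isometric to all of its rescalings, so $Y$ is not a metric cone. This proves Theorem \ref{thm:per}. \qed

\section{Complete Metrics: Proof of Theorem \ref{thm:main}}

\subsection{Filling in the end}
Fix $k\geq2$, and fix $s\in(0,1)$ as in Proposition \ref{pro:surj}. Let $G$ be the right inverse given there. Let $\chi(\tau)$ be a smooth function equal to $0$ for $\tau\leq2$ and to $1$ for $\tau\geq3$. On $X$, put
\[
\hat\psi=\chi(\tau)\,\psi_\epsilon(b\log\tau,z),\qquad\|\hat\psi\|_{C^{k+4,\alpha}}\leq c|\epsilon| .
\]
Using the complex structure of $g_{a,\beta}$, define for small $f\in\C^{k+4,\alpha}_s$
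\[
\mathcal S(f)=S\big(\omega+\ddb(\tau\hat\psi+f)\big)=\tau^{-1}\F^X_{a,\beta}(\hat\psi+f/\tau).
\]

On $\{\tau\geq3\}$ we have $\F^C_{a,\beta}(\hat\psi)=0$. So $\mathcal S(0)=O(\epsilon\tau^{-m-1})$ there, by \eqref{eq:diff}. On any fixed compact set, $\mathcal S(0)=O(\epsilon)$ by \eqref{eq:scal}. Hence
\[
\|\mathcal S(0)\|_{\C^{k,\alpha}_{s-2}}\leq c|\epsilon| .
\]

Write $\mathcal S(f)=\mathcal S(0)-\LL f+Q(f)$, where $\LL$ is the operator of $g_{a_*,\beta_0}$. Then $Q(0)=0$. Since $s<1$ and $\tau\geq1$, the $C^{k+4,\alpha}$ norm of $f/\tau$ is bounded by a multiple of $\|f\|=\|f\|_{\C^{k+4,\alpha}_s}$. Also $(a,\beta,\hat\psi)$ is within $O(\epsilon)$ of $(a_*,\beta_0,0)$. The uniform smoothness of $\F^X$ and the mean value theorem therefore give
\[
\|Q(f)-Q(f')\|_{\C^{k,\alpha}_{s-2}}\leq c\big(|\epsilon|+\|f\|+\|f'\|\big)\|f-f'\| .
\]

For small $\epsilon$, the map $u\mapsto\mathcal S(0)+Q(Gu)$ is thus a contraction of a ball of radius $O(\epsilon)$ in $\C^{k,\alpha}_{s-2}$. Let $u$ be its fixed point and put $f=Gu$. Then $\mathcal S(f)=0$ and $\|f\|\leq c|\epsilon|$. So
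\begin{equation}\label{eq:sol}
\omega_\epsilon=\omega+\ddb(\tau\hat\psi+f)
\end{equation}
is a scalar-flat K\"ahler form, smooth by elliptic regularity. Let $g$ be its metric, and let $g_0=g_{a,\beta_0}$, with the same $a=a(\epsilon)$.

\subsection{Properties of the metric}
The metric $g_0$ is scalar-flat and AC, which is (i). On the smooth manifold $X$, with $r=\tau^{1/2}$, we have
\[
|\nabla^j(g-g_0)|_{g_0}\leq c|\epsilon|\,r^{-j},\qquad0\leq j\leq k .
\]
For small $\epsilon$, it follows that $g$ is complete and satisfies \eqref{eq:hyp}.

The complex structures of $g$ and $g_0$ are identified with that of $X_a$ by the radial maps of Section \ref{ss:back}. Let $\Theta$ be the diffeomorphism comparing these two identifications. Both maps fix the zero section. Both K\"ahler classes restrict to $[\omega_B]$ on the zero section, onto which $X$ retracts. So the classes agree, and (ii) holds once $c|\epsilon|\leq\delta$.

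For (iii), let $\ell_j\to\infty$. After passing to a subsequence, $b\ell_j$ converges modulo $2\pi$ to some $\theta_0$. Pull back $e^{-\ell_j}g$ by the dilation $\tau\mapsto e^{\ell_j}\tau$. Because $s<1$, the contribution of $f$ in \eqref{eq:sol} tends to zero. So these metrics converge in $C^k_{\rm loc}(C)$ to the metric of
\[
\omega+\ddb\big(\tau\,\psi_\epsilon(b\log\tau+\theta_0,z)\big).
\]
This limit is isometric to $e^{-\theta_0/b}\omega^C_\epsilon$.

The region $\{\tau\leq\varrho\,e^{\ell_j}\}$ has rescaled diameter $O(\sqrt\varrho)+o(1)$, since $g$ is uniformly equivalent to $g_0$. Hence the convergence also holds in the pointed Gromov--Hausdorff sense, with limit $e^{-\theta_0/2b}Y$. Every value of $\theta_0$ occurs. So the tangent cones are exactly the spaces $\lambda Y$.

By Theorem \ref{thm:per}, their isometry classes are parametrized by the quotient of $\RR_{>0}$ by an infinite cyclic group, and none of them is a metric cone. This proves Theorem \ref{thm:main}. \qed

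\section{A Monotonicity Formula: Proof of Theorem \ref{thm:ineq}}

\subsection{Averages over level sets}
Now let $C$ be any K\"ahler cone, normalized by $\omega_C=\ddb r^2$, and put $t=\log r^2$. Let $\eta$ be the contact form and $\omega_B=d\eta=\ddb t$ the transverse K\"ahler form. Let $\Ric_B$ and $S_B$ be the transverse Ricci form and scalar curvature. Formula \eqref{eq:ddb} is local, so it holds for Reeb-invariant functions.

For a basic $(m,m)$-form $\gamma$ on $L$, write $\int\gamma=\int_L\eta\wedge\gamma$. Stokes' theorem holds for this integral. Put
\[
V=\int\omega_B^m,\qquad\sigma=V^{-1}\int S_B\,\omega_B^m .
\]
Since $S(\omega_C)=(S_B-nm)/r^2$, inequality \eqref{eq:ineq} says that $\sigma\geq nm$.

By averaging over the closure of the Reeb flow, we may assume that $\Phi$ is Reeb-invariant. Put
\[
\tau=\Phi_t,\qquad H=\Phi_{tt}.
\]
Uniform equivalence shows that $H$ is comparable to $e^t$. After integration, so are $\tau$ and $\Phi$, for large $t$.

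For large $\tau$, the level sets of $\tau$ are graphs over $L$. We use $\tau$ in place of $t$ as a coordinate, and set
\[
v=\Phi/\tau-t,\qquad\omega_v=\omega_B+i\partial_B\bar\partial_Bv ,
\]
where the derivatives along $L$ are now taken at fixed $\tau$. Completing the square in \eqref{eq:ddb} gives the Pedersen--Poon form \cite{PP} of the metric:
\begin{equation}\label{eq:pp}
\omega=\tau\,\omega_v+H^{-1}\,i\partial\tau\wedge\bar\partial\tau,\qquad\omega^n=n\,\tau^m\,d\tau\wedge\eta\wedge\omega_v^m .
\end{equation}
An overline denotes the average over a level set of $\tau$ with respect to the probability measure $\omega_v^m/V$.

\begin{lem}\label{lem:avg}
There are constants $A,A'$ such that
\[
\overline H=\frac{\sigma}{nm}\,\tau+A\tau^{1-m}+A'\tau^{-m}.
\]
\end{lem}

\begin{proof}
Let $F=\log\big(\omega^n/(dt\wedge\eta\wedge\omega_B^m)\big)$. Then $\Ric=\Ric_B-\ddb F$.

The gradient $\nabla^{1,0}\tau$ is the holomorphic vector field that acts as $\partial_t$ on invariant functions. It preserves $dt\wedge\eta\wedge\omega_B^m$. Hence
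\[
\langle\partial\tau,\partial F\rangle=F_t=\Delta\tau,\qquad|\partial\tau|^2=H .
\]
For a compactly supported function $f(\tau)$, two integrations by parts give
\[
0=\int_C fS\,\omega^n=n\int_Cf\,\Ric_B\wedge\omega^m-\int_Cf''H\,\omega^n .
\]
By \eqref{eq:pp} and the identity $m\int\Ric_B\wedge\omega_v^{m-1}=\sigma V$, the right side equals
\[
nV\int\big(\sigma\tau^{m-1}f-\tau^m\overline Hf''\big)\,d\tau.
\]
Thus $(\tau^m\overline H)''=\sigma\tau^{m-1}$.
\end{proof}

If $\Phi=r^2+c\,r^{4-2n}+\cdots$, as in the expansion of \cite{Y1}, then $A=(n-1)(n-2)c$. So Lemma \ref{lem:avg} is an exact, averaged form of the mass expansion, and it needs no convergence to a cone.

\subsection{The monotonicity formula}
Let
\[
\mathcal E(v)=\frac1{nV}\sum_{j=0}^m\int v\,\omega_v^j\wedge\omega_B^{m-j}
\]
be the Aubin--Mabuchi energy. Its first variation is $\overline{\delta v}$. Define
\[
\mathcal W(\tau)=\overline\Phi/\tau-\mathcal E(v).
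\]

\begin{pro}\label{pro:mono}
We have
\[
\frac{d\mathcal W}{d\tau}-\frac1{\overline H}=\mathcal N(\tau):=\frac{1}{\overline H^2}\,\overline{\Big(\frac{(H-\overline H)^2}{H}\Big)}+\frac{1}{\tau^{3}}\,\overline{|\partial_B\Phi|^2_{\omega_v}}\ \geq0 .
\]
\end{pro}

\begin{proof}
We have $\partial_\tau t=1/H$. Hence $\partial_\tau\Phi=\tau/H$ and $\partial_\tau v=-\Phi/\tau^2$. The measure varies by $\partial_\tau\omega_v^m=(\Delta_{\omega_v}\partial_\tau v)\,\omega_v^m$. Integrating by parts,
\[
\frac{d\overline\Phi}{d\tau}=\tau\,\overline{H^{-1}}+\tau^{-2}\,\overline{|\partial_B\Phi|^2_{\omega_v}},\qquad\frac{d\mathcal E}{d\tau}=-\frac{\overline\Phi}{\tau^2}.
\]
Therefore
\[
\frac{d\mathcal W}{d\tau}=\overline{H^{-1}}+\tau^{-3}\,\overline{|\partial_B\Phi|^2_{\omega_v}}.
\]
The first term in $\mathcal N$ equals $\overline{H^{-1}}-1/\overline H$, which gives the formula.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ineq}}
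Since $\Phi$ and $\tau$ are comparable to $e^t$, we have $v=-\log\tau+O(1)$. The number $\mathcal E(v)$ is the integral of $v$ against a probability measure. So $\mathcal W=\log\tau+O(1)$.

Since $\overline H$ is comparable to $\tau$, Lemma \ref{lem:avg} gives $\sigma>0$ and
\[
1/\overline H=nm/(\sigma\tau)+O(\tau^{-m-1}).
\]
Integrating Proposition \ref{pro:mono}, we obtain
\begin{equation}\label{eq:defect}
\Big(1-\frac{nm}{\sigma}\Big)\log\tau=\int_{\tau_0}^\tau\mathcal N+O(1).
\end{equation}
Hence $\sigma\geq nm$, which is \eqref{eq:ineq}.

Suppose now that $\sigma=nm$. Then $\int^\infty\mathcal N<\infty$, by \eqref{eq:defect}. Consider the rescaled potentials
\[
\Phi_\ell=e^{-\ell}\,\Phi(t+\ell,\cdot),\qquad\ell\to\infty.
\]
They are locally bounded, and their complex Hessians are uniformly equivalent to $\omega_C$.

We claim that they have uniform local bounds of all orders. In local coordinates, the logarithm of the determinant of the complex Hessian is bounded, and it is harmonic because $S=0$. By De Giorgi--Nash, it is uniformly H\"older continuous. The Evans--Krylov theorem for the complex Monge--Amp\`ere equation with H\"older right side \cite{W} then gives interior $C^{2,\alpha}$ bounds for some $\alpha>0$. Schauder estimates give the higher bounds.

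So every blow-down is $\ddb\Phi_\infty$, where $\Phi_\infty$ is a smooth subsequential limit of the $\Phi_\ell$. The function $\Phi_\infty$ is comparable to $e^t$ on all of $C$.

The measure $\mathcal N\,d\tau$ is invariant under this rescaling and has finite total mass. Hence $\mathcal N=0$ for $\Phi_\infty$. Together with Lemma \ref{lem:avg}, this gives $H=\overline H=\tau$ in the limit, that is,
\[
\partial_t^2\Phi_\infty=\partial_t\Phi_\infty.
\]
Since $\Phi_\infty\to0$ as $t\to-\infty$, we conclude that $\Phi_\infty=e^{t+u}$ for a basic function $u$ on $L$. So the blow-down is a K\"ahler cone metric, and it is scalar-flat as a smooth limit of scalar-flat metrics.

Finally, let $C$ be regular. Then $C$ is the complement of the zero section in a negative line bundle over a compact manifold $B$. Each blow-down gives a constant scalar curvature K\"ahler metric $\omega_B+\ddb u$ in the class $[\omega_B]$.

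By Berman--Berndtsson \cite{BB}, any two such metrics differ by an element of $\operatorname{Aut}_0(B)$. By the Matsushima--Lichnerowicz theorem, every holomorphic vector field on $B$ is the sum of a parallel field and a field with zeros. Parallel fields are Killing, so the automorphism can be taken in the subgroup generated by the fields with zeros. That subgroup lifts to the line bundle. After the lift, the two Hermitian metrics have the same curvature, so they differ by a constant. A dilation absorbs the constant, and the two cones are isometric. \qed

\begin{rem}\label{rem:sharp}
The metric \eqref{eq:sol} is circle-invariant and $\ddb$-exact on the end. On $X_a$ it is uniformly equivalent at infinity to the cone metric $\ddb|w|^{2\beta}$. By \eqref{eq:scal}, the total scalar curvature of that cone over its link is a positive multiple of $\beta_0-\beta=O(\epsilon^2)$. The tangent cones are not metric cones, so Theorem \ref{thm:ineq} forces $\beta<\beta_0$.

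Thus oscillation strictly lowers the growth of the metric, measured in the holomorphic coordinate $w$. In particular, the diffeomorphism $\Theta$ in Theorem \ref{thm:main}(ii) cannot be replaced by the identity.
\end{rem}

\begin{rem}
The construction does not apply when $n=2$, where every scalar-flat K\"ahler cone is flat. Our examples have fundamental group $\ZZ^2$, and we have not constructed simply connected ones. We also do not know whether Theorem \ref{thm:ineq} holds without Reeb invariance.
\end{rem}

\end{document}
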